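\documentclass[]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{coro}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newenvironment{proof}{{\medbreak\noindent\it Proof.}\,}{\hfill$\square$\medbreak}
\newcommand{\half}[1]{\lfloor #1/2\rfloor}

\begin{document}

\title{Well-balanced orientations of infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An orientation of a graph is {\bf well-balanced} if any two vertices that are joined by $\lambda$ edge-disjoint paths are joined by $\half{\lambda}$ arc-disjoint directed paths in each direction. Nash-Williams (1960) proved that every finite graph has such an orientation, and he conjectured the same for infinite graphs. Thomassen (2016) showed that every $8k$-edge-connected graph has a $k$-arc-strong orientation. The optimal bound $2k$ was later obtained for graphs with countably many edge-ends, and the conjecture itself for rayless graphs. We prove the conjecture for graphs of every cardinality. In particular, every $2k$-edge-connected graph has a $k$-arc-strong orientation. Our orientation is also as balanced as possible at every vertex, and for locally finite graphs it can be chosen to be well-balanced between ends as well as between vertices. We close with some open problems.
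\end{abstract}
\noindent{\bf Keywords:} \texttt{Infinite graph; well-balanced orientation; edge-connectivity; splitting off; ends}

\section{Introduction}\label{intro}

We refer to \cite{bang2009} for terminology on digraphs and to \cite{diestel} for infinite graphs; further definitions are collected in Section \ref{sec-prelim}. Graphs may be infinite and may have parallel edges, but they have no loops. Paths are finite, and in a digraph they are directed.

For distinct vertices $x,y$ of a graph $G$, let $\lambda_G(x,y)$ be the largest cardinality of a set of edge-disjoint paths between $x$ and $y$. For a digraph $D$, let $\lambda_D(x,y)$ be the largest cardinality of a set of arc-disjoint paths from $x$ to $y$. We call $D$ {\bf $k$-arc-strong} if $\lambda_D(x,y)\geq k$ for all distinct $x,y$. An orientation $D$ of $G$ is {\bf well-balanced} if
$$\lambda_D(x,y)\geq \half{\lambda_G(x,y)}\quad\mbox{for all distinct vertices }x,y,$$
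where $\half{\kappa}=\kappa$ for an infinite cardinal $\kappa$. One cannot ask for more in both directions at once, as a minimum cut between $x$ and $y$ shows. A well-balanced orientation is {\bf best-balanced} if, in addition, $|d^+(v)-d^-(v)|\leq 1$ at every vertex of finite degree and $d^+(v)=d^-(v)$ at every vertex of infinite degree.

Robbins \cite{robbins} proved that every finite 2-edge-connected graph has a strong orientation. Nash-Williams found the following generalization.

\begin{thm}\cite{nash1960}\label{thm-NW}
Every finite graph has a best-balanced orientation. In particular, every finite $2k$-edge-connected graph has a $k$-arc-strong orientation.
\end{thm}

The question of whether finiteness is needed goes back to Nash-Williams \cite{nash1960,nash1969}; see \cite{akp,pitz} for its history. It has a strong form and a weak form.

\begin{conj}[Nash-Williams]\label{conj-strong}
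Every graph has a well-balanced orientation.
\end{conj}

\begin{conj}[Nash-Williams]\label{conj-weak}
For every positive integer $k$, every $2k$-edge-connected graph has a $k$-arc-strong orientation.
\end{conj}

Egyed \cite{egyed} had already proved the case $k=1$ of Conjecture \ref{conj-weak}. The first bound for general $k$ is due to Thomassen.

\begin{thm}\cite{thomassen2016}
Every $8k$-edge-connected graph has a $k$-arc-strong orientation.
\end{thm}

The bound was reduced to $4k$ in work of Assem \cite{assem} and of Assem, Koloschin and Pitz \cite{akp}. The latter authors also reached the optimal bound under a restriction on the ends.

\begin{thm}\cite{akp}
Every $2k$-edge-connected locally finite graph with countably many ends has a $k$-arc-strong orientation.
\end{thm}

Aurichi, Magalh\~aes J\'unior and Pinto \cite{aurichi} extended this to all graphs with countably many edge-ends. They also reduced Conjecture \ref{conj-strong} to locally finite graphs and studied a variant with topological paths. Pitz and Stegemann proved Conjecture \ref{conj-strong} for graphs that contain no one-way infinite path.

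\begin{thm}\cite{pitz}
Every rayless graph has a well-balanced orientation.
\end{thm}

These are the strongest earlier results known to us. We prove both conjectures in full. Components can be oriented separately, so we state the result for connected graphs. A {\bf bond} of a connected graph is a cut whose two sides are non-empty and induce connected subgraphs.

\begin{thm}\label{thm-main}
Every connected graph $G$ has a best-balanced orientation in which every infinite bond $B$ has $|B|$ arcs in each direction. Given finitely many pairwise edge-disjoint finite subgraphs of $G$, the orientation can be chosen to be best-balanced on each of them as well.
\end{thm}

\begin{coro}\label{coro-weak}
A graph has a $k$-arc-strong orientation if and only if it is $2k$-edge-connected.
\end{coro}

A compactness argument alone does not prove this, because it controls only the finite cuts. For example, take the two-way infinite ladder, direct its two rails in opposite directions, and direct every rung from the first rail to the second. Every non-empty finite cut has an arc in each direction, but there is no path from the second rail to the first.

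We deal with the infinite cuts in a way that resembles an idea of Bang-Jensen and Wang \cite{bangwang}. To decompose a split digraph into two strong spanning subdigraphs, they repair the connectivity of its semicomplete part with paths through the other vertices. They split these paths off, apply a theorem that is known for the repaired part, and lift the result. We repair finite sets of vertices in the same spirit, infinitely often and with new edges each time. This gives edge-disjoint finite 2-edge-connected subgraphs, chosen so that every infinite bond meets infinitely many of them. A theorem of Kir\'aly and Szigeti \cite{kiraly} on finite graphs, together with compactness, then makes all these subgraphs strong while keeping the finite cuts well-balanced. Splitting off is also the main tool in \cite{assem,akp,thomassen2016}, where it is used to build an orientation step by step. Here no edge is oriented until all the subgraphs have been chosen.

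Section \ref{sec-prelim} contains the tools we need, and Theorem \ref{thm-main} is proved in Section \ref{sec-proof}. In Section \ref{sec-ends} we strengthen it for locally finite graphs by allowing ends in place of vertices (Theorem \ref{thm-ends}). Section \ref{sec-problem} contains open problems.

\section{Preliminaries}\label{sec-prelim}

Let $G=(V,E)$ be a graph and let $X\subseteq V$. We write $G\langle X\rangle$ for the subgraph induced by $X$, and we call $X$ connected if it is non-empty and $G\langle X\rangle$ is connected. The {\bf cut} $\delta(X)$ is the set of edges with exactly one end in $X$, and $d(X)=|\delta(X)|$. In an orientation, $d^+(X)$ and $d^-(X)$ count the arcs that leave and enter $X$. A subscript names the graph when this is needed. A subgraph {\bf meets} a cut if it contains an edge of that cut. A graph is {\bf 2-edge-connected} if it is connected, has at least two vertices and has no bridge. Countable sets may be finite.

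\subsection{Cuts and bonds}

For disjoint sets $A,B\subseteq V$, an $(A,B)$-path starts in $A$, ends in $B$ and has no other vertex in $A\cup B$. We use Menger's theorem in the following form: in any digraph, the largest cardinality of a set of arc-disjoint $(A,B)$-paths equals the minimum of $d^+(X)$ over all $X$ with $A\subseteq X\subseteq V-B$. The same holds for edge-disjoint paths and $d(X)$ in a graph. If the minimum is finite, this follows from the usual augmenting path argument. If it is infinite, any maximal set of arc-disjoint $(A,B)$-paths is large enough, since its arcs separate $A$ from $B$.

Deleting a proper subset of a bond leaves a connected graph, so no bond properly contains a non-empty cut. The next lemma lets us pass from cuts to bonds without changing the side on which an edge starts.

\begin{lem}\label{lem-bond}
Let $G$ be a connected graph, let $A,B$ be connected sets and let $A\subseteq X\subseteq V-B$. Then there is a set $Z$ with $A\subseteq Z\subseteq V-B$ such that $\delta(Z)$ is a bond and, for every edge $uv$ with $u\in Z$ and $v\notin Z$, we have $u\in X$ and $v\notin X$. In particular $\delta(Z)\subseteq\delta(X)$, and $d^+(Z)\leq d^+(X)$ in every orientation of $G$.
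\end{lem}
\begin{proof}
Let $X'$ be the vertex set of the component of $G\langle X\rangle$ that contains $A$. Let $Y$ be the vertex set of the component of $G-X'$ that contains $B$, and put $Z=V-Y$. Every component of $G-X'$ has a neighbor in $X'$, so $Z$ is connected and $\delta(Z)$ is a bond. If $uv$ is an edge with $u\in Z$ and $v\in Y$, then $u\in X'$. Moreover $v\notin X$, since otherwise $v$ would belong to $X'$.
\end{proof}

We reduce uncountable graphs to countable ones by a theorem of Laviolette, as was done in \cite{thomassen2016}. We need only the following part of his theorem on bond-faithful decompositions.

\begin{thm}\cite{laviolette}\label{thm-Lav}
The edge set of every connected simple graph $G$ can be partitioned into the edge sets of countable connected subgraphs such that every finite bond of any of these subgraphs is a bond of $G$.
\end{thm}

\subsection{Repairing a finite set of vertices}

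{\bf Splitting off} a path means replacing it by one edge between its ends. Once this edge has been oriented, {\bf lifting} it restores the path and directs it in the same way. Unlike in \cite{bangwang}, the part that we repair only has to remain finite. We may therefore keep the inner vertices of the added paths and work with the lifted subgraph directly.

\begin{lem}\label{lem-repair}
Every finite set $T$ of vertices of a 2-edge-connected graph is contained in a finite 2-edge-connected subgraph.
\end{lem}
\begin{proof}
We may assume that $|T|\geq 2$. Fix $t\in T$, and for each $u\in T-t$ choose two edge-disjoint paths between $t$ and $u$. In the union of two such paths all degrees are even, so each of its edges lies on a cycle. Hence the union of all the chosen paths is finite, connected and bridgeless.
\end{proof}

\subsection{Simultaneous orientations of finite graphs}

A {\bf pairing} of a finite graph $H$ is a set $M$ of new edges that forms a perfect matching on the vertices of odd degree in $H$. Nash-Williams derived Theorem \ref{thm-NW} from the following result.

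\begin{thm}\cite{nash1960}\label{thm-pairing}
Every finite graph $H$ has a pairing $M$ such that $d_H(X)-d_M(X)\geq 2\half{\lambda_H(x,y)}$ whenever $X\subseteq V(H)$, $x\in X$ and $y\in V(H)-X$.
\end{thm}

The next theorem is due to Kir\'aly and Szigeti. Since our proof rests on it, we recall how it follows from Theorem \ref{thm-pairing}.

\begin{thm}\cite{kiraly}\label{thm-KS}
Let $H_1,\ldots,H_t$ be pairwise edge-disjoint subgraphs of a finite graph $H$. Then $H$ has a best-balanced orientation whose restriction to each $H_i$ is best-balanced.
\end{thm}
\begin{proof}
By adding isolated vertices and one more subgraph, we may assume that the $H_i$ are spanning and that their edge sets partition $E(H)$. Let $M,M_1,\ldots,M_t$ be pairings of $H,H_1,\ldots,H_t$ as in Theorem \ref{thm-pairing}. For an oriented graph $J$ on $V(H)$ put $b_J(X)=d_J^+(X)-d_J^-(X)$, and note that $b_J(X)=\sum_{v\in X}b_J(\{v\})$.

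The disjoint union of $M,M_1,\ldots,M_t$ has even degree at every vertex, so it has an orientation with $b_M+\sum_i b_{M_i}=0$. All degrees of $H_i+M_i$ are even, and $|b_{M_i}(X)|\leq d_{M_i}(X)\leq d_{H_i}(X)$ for every $X$. By the theorem of Ford and Fulkerson on eulerian orientations of mixed graphs \cite{ford}, these two conditions imply that $H_i$ has an orientation with $b_{H_i}=-b_{M_i}$. Together these orientations give an orientation of $H$ with $b_H=b_M$. Hence, for $x\in X$ and $y\notin X$,
$$d_H^+(X)=\frac{d_H(X)+b_M(X)}{2}\geq\frac{d_H(X)-d_M(X)}{2}\geq\half{\lambda_H(x,y)}.$$
Also $|b_H(\{v\})|\leq d_M(\{v\})\leq 1$ for every vertex $v$. By Menger's theorem the orientation of $H$ is best-balanced. The same calculation with $M_i$ applies to $H_i$.
\end{proof}

\section{The proof of Theorem \ref{thm-main}}\label{sec-proof}

We begin with a statement about undirected graphs.

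\begin{definition}
A {\bf barrier system} of a connected graph $G$ is a family $\mathcal K$ of pairwise edge-disjoint finite 2-edge-connected subgraphs of $G$ such that every infinite bond $B$ of $G$ is met by $|B|$ members of $\mathcal K$.
\end{definition}

A barrier system remains one when finitely many members are removed. We will show that every connected graph has a barrier system.

\begin{lem}\label{lem-finite}
Let $G$ be 2-edge-connected and let $F$ be a finite non-empty set of edges. Let $F'$ consist of $F$ and all bridges of $G-F$. Then $F'$ is finite, $G-F'$ has finitely many components, and each of them is 2-edge-connected or a single vertex.
\end{lem}
\begin{proof}
Let $U$ be the finite set of ends of the edges in $F$. For every two vertices of $U$ in the same component of $G-F$, fix a path between them in $G-F$. Let $e$ be a bridge of $G-F$. Each of the two components of $G-F-e$ that contain an end of $e$ has a vertex in $U$, since otherwise $e$ would be a bridge of $G$. Thus $e$ lies on one of the finitely many fixed paths, and so $F'$ is finite.

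As $G$ is connected, $G-F'$ has finitely many components. Every edge of $G-F'$ lies on a cycle of $G-F$. Such a cycle contains no bridge of $G-F$, so it is a cycle of $G-F'$. Hence $G-F'$ has no bridge.
\end{proof}

The next lemma is the main step. At each stage we take the vertices at which a component is attached to the edges already used, and we repair this finite set inside the component.

\begin{lem}\label{lem-countable}
Every countable 2-edge-connected graph $G$ has a barrier system.
\end{lem}
\begin{proof}
If $E$ is finite, the empty family will do. So let $E=\{e_1,e_2,\ldots\}$ be infinite. We define finite sets $F_1\subseteq F_2\subseteq\cdots$ of edges with $e_n\in F_n$, starting from $F_1=\{e_1\}$.

Given $F_n$, let $F_n'$ consist of $F_n$ and the bridges of $G-F_n$. For every component $C$ of $G-F_n'$ with at least two vertices, let $T_C$ be the set of vertices of $C$ that are incident with an edge of $F_n'$. By Lemma \ref{lem-finite}, there are finitely many such components, each of them is 2-edge-connected, and each $T_C$ is finite. By Lemma \ref{lem-repair}, $C$ has a finite 2-edge-connected subgraph $K_C$ containing $T_C$. Let $\mathcal K_n$ be the set of these subgraphs, and put
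$$F_{n+1}=F_n'\cup\{e_{n+1}\}\cup\bigcup_{K\in\mathcal K_n}E(K).$$
The members of $\mathcal K_n$ are disjoint and their edges lie in $F_{n+1}-F_n$. Hence the members of $\mathcal K=\bigcup_n\mathcal K_n$ are pairwise edge-disjoint.

Let $\delta(X)$ be an infinite bond, and fix one of its edges $xy$, with $x\in X$. It suffices to show that some member of $\mathcal K_n$ meets $\delta(X)$ whenever $xy\in F_n$, since this holds for all large $n$. As $F_n'$ is finite, some edge of $\delta(X)$ lies in a component $C$ of $G-F_n'$. Thus $C$ has a vertex $u\in X$ and a vertex outside $X$.

Since $X$ is connected, $G\langle X\rangle$ contains a path from $u$ to $x$. Let $z$ be the first vertex of this path that is incident with an edge of $F_n'$. It exists because $xy\in F_n'$. The path from $u$ to $z$ uses no edge of $F_n'$, so $z\in V(C)$, and hence $z\in T_C\cap X$. The same argument with $V-X$ and $y$ shows that $T_C$ has a vertex outside $X$. As $K_C$ is connected and contains $T_C$, it meets $\delta(X)$.
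\end{proof}

\begin{lem}\label{lem-barrier}
Every connected graph $G$ has a barrier system.
\end{lem}
\begin{proof}
Suppose first that $G$ is countable. Delete all bridges, apply Lemma \ref{lem-countable} to each remaining component with at least two vertices, and take the union of the resulting families. Let $\delta(X)$ be an infinite bond of $G$. Since $X$ and $V-X$ are connected, any two edges of $\delta(X)$ lie on a common cycle. So all of them lie in one of these components, say $C$. A path of $G$ between two vertices of $C$ cannot use a bridge and therefore stays in $C$. It follows that $V(C)\cap X$ and $V(C)-X$ are connected in $C$. Thus $\delta(X)$ is a bond of $C$, and infinitely many members of the family meet it.

Next let $G$ be simple and of any cardinality. Take subgraphs as in Theorem \ref{thm-Lav}, and let $\mathcal K$ be the union of barrier systems of these countable graphs. Let $B$ be an infinite bond of $G$, and let $H$ be one of the subgraphs that meets $B$. Then $B\cap E(H)$ is a non-empty cut of $H$. By Lemma \ref{lem-bond}, applied to the two ends of one of its edges, it contains a bond $B'$ of $H$. If $B'$ were finite, it would be a bond of $G$ properly contained in $B$, which is impossible. So $B'$ is infinite, and infinitely many members of $\mathcal K$ inside $H$ meet $B$. This is enough when $B$ is countable. When $B$ is uncountable, it is met by $|B|$ of the countable subgraphs and hence by $|B|$ members of $\mathcal K$.

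Finally, if $G$ has parallel edges, subdivide every edge once to obtain a simple graph $G'$. Every 2-edge-connected subgraph of $G'$ is the subdivision of a 2-edge-connected subgraph of $G$. Given a bond $\delta(X)$ of $G$, add to $X$ the new vertices on all edges with an end in $X$. This gives a bond of $G'$ consisting of one half of each edge of $\delta(X)$. Hence a barrier system of $G'$ yields one of $G$.
\end{proof}

We now turn to orientations.

\begin{lem}\label{lem-compact}
Let $\mathcal H$ be a family of pairwise edge-disjoint finite subgraphs of a graph $G$. Then $G$ has an orientation with the following properties.

(a) Its restriction to each member of $\mathcal H$ is best-balanced.

(b) $|d^+(v)-d^-(v)|\leq 1$ for every vertex $v$ of finite degree.

(c) $d^+(X)\geq\half{\lambda_G(x,y)}$ whenever $\delta(X)$ is finite, $x\in X$ and $y\notin X$.
\end{lem}
\begin{proof}
Identify the set of orientations of $G$ with the compact space $\{0,1\}^E$. Each single condition in (a), (b) or (c) depends on finitely many edges and therefore defines a closed set. It suffices to satisfy any finite set of these conditions.

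Given such a finite set, let $H$ be a finite subgraph of $G$ that contains
\begin{itemize}\item every member of $\mathcal H$ that occurs in a chosen condition of type (a),
\item every vertex $v$ that occurs in a chosen condition of type (b), with all its edges, and
\item for every chosen condition $(X,x,y)$ of type (c), the vertices $x,y$ and $\lambda_G(x,y)$ edge-disjoint paths between them.
\end{itemize}
This is possible because $\lambda_G(x,y)\leq d(X)$ is finite in the last case. Orient $H$ by Theorem \ref{thm-KS}, applied to the chosen members of $\mathcal H$, and orient the other edges of $G$ arbitrarily. The chosen conditions of types (a) and (b) hold. For a chosen condition of type (c), we have $\lambda_H(x,y)=\lambda_G(x,y)$. So there are $\half{\lambda_G(x,y)}$ arc-disjoint paths from $x$ to $y$, and each contains an arc leaving $X$.
\end{proof}

\noindent{\bf Completing the proof of Theorem \ref{thm-main}.}
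\medskip

Let $\mathcal K$ be a barrier system of $G$, which exists by Lemma \ref{lem-barrier}. To balance the vertices of infinite degree, we also reserve some pairs of bridges. Fix a vertex $r$. Say that a bridge $vw$ {\bf belongs to} $v$ if it separates $w$ from $r$. Every bridge belongs to exactly one of its ends. At most one bridge at $v$ does not belong to $v$, because such a bridge is the last edge of every path from $r$ to $v$. For every vertex $v$ to which infinitely many bridges belong, partition these bridges into pairs. Each pair forms a path of length two with middle vertex $v$. Let $\mathcal P$ be the family of all these paths. A best-balanced orientation of such a path is just one obtained by splitting it off, orienting the new edge and lifting.

Members of $\mathcal K$ contain no bridge of $G$, so the members of $\mathcal K\cup\mathcal P$ are pairwise edge-disjoint. Remove the finitely many members that share an edge with one of the subgraphs prescribed in the theorem. Let $\mathcal H$ consist of the remaining members and the prescribed subgraphs, and let $D$ be an orientation given by Lemma \ref{lem-compact}. By (a), $D$ is best-balanced on each prescribed subgraph. We check the other three assertions.

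\medskip\noindent{\it Infinite bonds.} Let $\delta(X)$ be an infinite bond. It is met by $d(X)$ of the remaining members of $\mathcal K$. Each of them is 2-edge-connected, so by (a) it is strong in $D$. It therefore contains an arc leaving $X$ and an arc entering $X$. Since the members are edge-disjoint,
\begin{equation}\label{eq-bond}
d^+(X)=d^-(X)=d(X)\quad\mbox{for every infinite bond }\delta(X).
\end{equation}

\medskip\noindent{\it Local connectivity.} Let $x,y$ be distinct vertices, and let $X$ be any set with $x\in X$ and $y\notin X$. By Lemma \ref{lem-bond} there is a bond $\delta(Z)$ with $x\in Z$, $y\notin Z$ and $d^+(Z)\leq d^+(X)$. If $\delta(Z)$ is finite, then $d^+(Z)\geq\half{\lambda_G(x,y)}$ by (c). If it is infinite, then $d^+(Z)=d(Z)\geq\lambda_G(x,y)$ by (\ref{eq-bond}). In both cases $d^+(X)\geq\half{\lambda_G(x,y)}$. By Menger's theorem, $D$ is well-balanced.

\medskip\noindent{\it Degrees.} Vertices of finite degree are covered by (b), so let $v$ have infinite degree $\kappa$. If $\kappa$ of the edges at $v$ are bridges, then $\mathcal H$ contains $\kappa$ paths of $\mathcal P$ with middle vertex $v$. By (a), each has one arc entering $v$ and one leaving $v$, so $d^+(v)=d^-(v)=\kappa$.

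Otherwise, $\kappa$ of the edges at $v$ are not bridges. These edges are partitioned into the bonds $\delta(Y)$ with $d(Y)\geq 2$, where $Y$ ranges over the vertex sets of components of $G-v$. For such a set $Y$ and a neighbor $w\in Y$ of $v$ we have $\lambda_G(v,w)\geq 2$. Since $D$ is well-balanced, $d^-(Y)\geq 1$, and by (\ref{eq-bond}) we have $d^-(Y)=d(Y)$ if $d(Y)$ is infinite. Consequently the sum of these values $d^-(Y)$ is infinite, and $d(Y)\leq\aleph_0\cdot d^-(Y)$ for each $Y$. The sum is therefore $\kappa$, which gives $d^+(v)=\kappa$. In the same way $d^-(v)=\kappa$. This proves the theorem. \hfill$\square$

\medskip
Corollary \ref{coro-weak} follows at once. A well-balanced orientation of a $2k$-edge-connected graph is $k$-arc-strong. Conversely, in a $k$-arc-strong orientation every cut with two non-empty sides has at least $k$ arcs in each direction.

\section{Arc-disjoint rays in locally finite graphs}\label{sec-ends}

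Throughout this section $G$ is connected and {\bf locally finite}, that is, all its degrees are finite. A {\bf ray} is a one-way infinite path and a {\bf double ray} is a two-way infinite path. Two rays are equivalent if, for every finite set $S$ of vertices, they have tails in the same component of $G-S$. The equivalence classes are the {\bf ends} of $G$. A {\bf point} is a vertex or an end.

If $\delta(X)$ is finite, then either all rays of a given end have a tail in $X$, or all have a tail in $V-X$. In the first case we say that the end {\bf lies in} $X$. Since $G$ is locally finite, any two distinct points $p,q$ are separated by a finite cut. We define $\lambda_G(p,q)$ as the minimum of $d(X)$ over all finite cuts $\delta(X)$ such that $p$ lies in $X$ and $q$ does not. For two vertices this agrees with the earlier definition.

In an orientation of $G$, a {\bf $(p,q)$-line} is a consistently directed path, ray or double ray that runs from $p$ to $q$. If $p$ is an end, this means that the line has no first vertex and its backward tail belongs to $p$. If $q$ is an end, it means that the line has no last vertex and its forward tail belongs to $q$.

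\begin{thm}\label{thm-ends}
If $G$ is connected and locally finite, then the orientation in Theorem \ref{thm-main} can be chosen so that it has $\half{\lambda_G(p,q)}$ arc-disjoint $(p,q)$-lines for all distinct points $p,q$.
\end{thm}

We first strengthen Lemma \ref{lem-compact}.

\begin{lem}\label{lem-compact2}
If $G$ is connected and locally finite, then Lemma \ref{lem-compact} holds with (c) replaced by the following condition.

(c$'$) $d^+(X)\geq\half{\lambda_G(p,q)}$ whenever $\delta(X)$ is finite, the point $p$ lies in $X$ and the point $q$ does not.
\end{lem}
\begin{proof}
As before, it suffices to satisfy finitely many conditions. Let $S$ be a finite non-empty set of vertices that contains the vertices of the subgraphs in the chosen conditions of type (a), the vertices in those of type (b), and both end-vertices of every edge in the cuts of those of type (c$'$). The graph $G-S$ has finitely many components. Contracting each of them to a vertex gives a finite graph $H$, whose edges are the edges of $G$ with an end-vertex in $S$. Orient $H$ by Theorem \ref{thm-KS}, applied to the chosen subgraphs, and orient the other edges arbitrarily. The chosen conditions of types (a) and (b) hold.

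Consider a chosen condition $(X,p,q)$ of type (c$'$). Every component of $G-S$ lies on one side of $\delta(X)$, so $\delta(X)$ is also a cut of $H$. Each point lies in $S$ or in a unique component of $G-S$, and so determines a vertex of $H$. The vertices $p',q'$ determined by $p,q$ are on the corresponding sides of this cut. Every cut of $H$ between $p'$ and $q'$ is a finite cut of $G$ between $p$ and $q$. Hence $\lambda_H(p',q')\geq\lambda_G(p,q)$, and the condition follows.
\end{proof}

Call a set $W\subseteq V$ a {\bf region} if $\delta(W)$ is a finite bond. Given an orientation, a region $W$ is {\bf tight for} a point $q$ if $q$ lies in $W$ and $d^-(W')\geq d^-(W)$ for every region $W'\subseteq W$ in which $q$ lies. The next lemma is a directed version of the standard construction of rays through nested minimum cuts; compare the boundary-linked sets of \cite{thomassen2016}.

\begin{lem}\label{lem-tight}
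Let $D$ be an orientation of $G$ that satisfies (\ref{eq-bond}), and let $W$ be tight for $q$. Then the arcs entering $W$ are the first arcs of arc-disjoint lines to $q$ whose vertices, apart from the first, all lie in $W$.
\end{lem}
\begin{proof}
Let $B=\{q\}$ if $q$ is a vertex, and otherwise let $B\subseteq W$ be any region in which $q$ lies. We first show that there are $d^-(W)$ arc-disjoint $(V-W,B)$-paths. Let $V-W\subseteq X\subseteq V-B$. Since $V-W$ and $B$ are connected, Lemma \ref{lem-bond} gives a bond $\delta(Z)$ with $B\subseteq V-Z\subseteq W$ and $d^+(Z)\leq d^+(X)$. If this bond is infinite, then $d^+(Z)$ is infinite by (\ref{eq-bond}). If it is finite, then $V-Z$ is a region inside $W$ in which $q$ lies, so $d^+(Z)\geq d^-(W)$. The paths now exist by Menger's theorem. Every arc entering $W$ is the first arc of exactly one of them. This proves the lemma when $q$ is a vertex.

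Now let $q$ be an end, and enumerate the vertices of $G$. We define regions $W=W_1\supseteq W_2\supseteq\cdots$, all tight for $q$. Given $W_n$, choose a finite connected set $S_n$ that contains the first $n$ vertices and the end-vertices of all edges in $\delta(W_n)$. The vertex set $C_n$ of the component of $G-S_n$ in which $q$ lies is a region, and $C_n\subseteq W_n$. Among the regions contained in $C_n$ in which $q$ lies, let $W_{n+1}$ minimize $d^-$. Then $W_{n+1}$ is tight for $q$.

By the first paragraph, the arcs entering $W_n$ are the first arcs of arc-disjoint $(V-W_n,W_{n+1})$-paths. Each of these paths has length at least two and has its inner vertices in $W_n-W_{n+1}$. Its last arc enters $W_{n+1}$ and is therefore the first arc of a unique path of the next system. Joining the paths along these common arcs gives arc-disjoint directed rays, one starting with each arc that enters $W$. Every such ray has a tail in each $C_n$. Since every finite set of vertices is contained in some $S_n$, the ray belongs to $q$.
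\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-ends}.}
Carry out the proof of Theorem \ref{thm-main} with Lemma \ref{lem-compact2} in place of Lemma \ref{lem-compact}. The resulting orientation $D$ satisfies (\ref{eq-bond}) and (c$'$).

Let $p,q$ be distinct points and take a finite cut that separates them. On each side, represent the point by a connected set, namely the vertex itself or the vertex set of a ray of the end. Lemma \ref{lem-bond} then gives a region in which $q$ lies and $p$ does not. Choose such a region $W$ with $d^-(W)$ minimum. By (c$'$) we have $d^-(W)\geq\half{\lambda_G(p,q)}$.

By its choice, $W$ is tight for $q$ in $D$, and $V-W$ is tight for $p$ in the converse of $D$. The converse also satisfies (\ref{eq-bond}). Two applications of Lemma \ref{lem-tight} extend the arcs entering $W$ forwards to $q$ inside $W$ and backwards to $p$ inside $V-W$. This gives $d^-(W)$ arc-disjoint $(p,q)$-lines. \hfill$\square$

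\section{Remarks and further open problems}\label{sec-problem}

For finite graphs, Theorem \ref{thm-KS} allows any subgraph to be well-balanced together with the whole graph. Theorem \ref{thm-main} extends this to finite subgraphs of infinite graphs. Our proof does not cover infinite subgraphs, because a barrier system of the subgraph may share edges with one of the whole graph.

\begin{problem}
Let $H$ be a subgraph of a graph $G$. Must $G$ have a well-balanced orientation whose restriction to $H$ is well-balanced?
\end{problem}

Jackson \cite{jackson} proved that in every finite $2k$-arc-strong digraph one can delete one arc from each 2-cycle so that the result is $k$-arc-strong. Corollary \ref{coro-weak} gives this for infinite symmetric digraphs. For general digraphs our method would need a directed analogue of Lemma \ref{lem-finite}, and deleting finitely many arcs from a highly arc-strong digraph can leave infinitely many strong components.

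\begin{problem}
Does Jackson's theorem hold for all infinite digraphs?
\end{problem}

Local finiteness was used in Section \ref{sec-ends} both to obtain finite contractions and to construct the rays.

\begin{problem}
Does Theorem \ref{thm-ends} extend to all connected graphs, with edge-ends in place of ends?
\end{problem}

\end{document}
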